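\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tw}{\operatorname{tw}}

\title{Hyperbolic spaces of optimal dimension\\ in Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\HH^n$ almost-isometrically embeds in the Teichm\"uller
space of the sphere with $p$ punctures, with quasi-convex image in the
thick part, if and only if $n\le p-3$. For the closed surface of genus
$g$ such an embedding exists when $n\le 2g-1$, and does not exist when
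$n>4g-5$. The surfaces in the construction of Leininger and Schleimer
have genus exponential in $n$.
\end{abstract}

\section{Introduction}

Let $S_{g,p}$ be the orientable surface of genus $g$ with $p$
punctures. We give the Teichm\"uller space $\T(S)$ the metric
$\frac12\log(\text{dilatation})$, and $\HH^n$ has curvature $-1$. An
embedding is \emph{almost-isometric} if it distorts distances by a
bounded additive error. Call an embedding into $\T(S)$ \emph{stable} if
its image is quasi-convex and lies in some thick part
$\T_\epsilon(S)$. Leininger and Schleimer \cite{LS} proved that every
$\HH^n$ has a stable almost-isometric embedding into the Teichm\"uller
space of some surface. Our main theorem says how small the surface can
be.

\begin{theorem}\label{T:main}
Let $n\ge2$.
\begin{enumerate}
\item There is a stable almost-isometric embedding
$\HH^n\to\T(S_{0,p})$ if and only if $n\le p-3$.
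\item If $g\ge1$ and $n\le 2g-1+\lfloor p/2\rfloor$, there is a stable
almost-isometric embedding $\HH^n\to\T(S_{g,p})$.
\end{enumerate}
\end{theorem}

For punctured surfaces of positive genus we reach higher dimensions,
with an arbitrarily small multiplicative error.

\begin{theorem}\label{T:punctured}
Let $g,p\ge1$ and $2\le n\le 2g+p-2$. For every $\lambda>1$ there are a
constant $C$ and a stable $(\lambda,C)$--quasi-isometric embedding
$\HH^n\to\T(S_{g,p})$.
\end{theorem}

The obstruction is cohomological, and follows quickly from theorems of
Harer and Sauer.

\begin{proposition}\label{P:upper}
Suppose that $\HH^n$, $n\geq 2$, quasi-isometrically embeds in
$\T(S_{g,p})$ with image in a thick part. Then $n\le p-3$ if $g=0$,
$n\le4g-5$ if $p=0$, and $n\le4g+p-4$ otherwise.
\end{proposition}

So the dimension in Theorem~\ref{T:main} is optimal for all punctured
spheres and for the closed surface of genus two, where it is three. The
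dimension in Theorem~\ref{T:punctured} is optimal for all punctured
tori. The least genus $g(n)$ of a closed surface admitting a stable
almost-isometric embedding of $\HH^n$ satisfies
\[
(n+5)/4\ \le\ g(n)\ \le\ \lceil (n+1)/2\rceil .
\]
In \cite{LS} each new dimension costs a further branched cover, so the
genus there grows at least exponentially. We know of no better earlier
bound. We do not determine the exact answer in higher genus.

\begin{question}
For $g\ge3$, which $n$ between $2g-1$ and $4g-5$ is the largest for
which $\HH^n$ has a stable quasi-isometric embedding in $\T(S_{g,0})$?
\end{question}

The motivation in \cite{LS} is the search for convex cocompact surface
subgroups of mapping class groups \cite{FM}. Kent and Leininger
\cite{KL} have since found purely pseudo-Anosov surface subgroups. Our
embeddings are not equivariant, and do not settle that problem. The
closest later work on the non-equivariant side is by Chaika and Hensel
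\cite{CH}, who join thick laminations by paths of uniformly thick
laminations. Like them, we concatenate mapping classes from a finite
set and certify thickness in the curve complex $\C(S)$.

A quasi-convex subset of the thick part quasi-isometrically embeds in
$\C(S)$ \cite{Ham}. Bestvina and Bromberg \cite{BB} proved that
$\C(S_{0,p})$ has asymptotic dimension at most $p-3$, while $\HH^n$ has
asymptotic dimension $n$. This gives the following.

\begin{corollary}
For $n\ge2$, the space $\HH^n$ quasi-isometrically embeds in
$\C(S_{0,p})$ if and only if $n\le p-3$. For $g\ge2$, the space
$\HH^{2g-1}$ quasi-isometrically embeds in $\C(S_{g,0})$.
\end{corollary}

Here is the idea of the proof. We map the horospheres of $\HH^{k+1}$,
each a copy of $\RR^k$, into the mapping class group one after another.
To pass from one to the next, we follow it by a simplicial map
$\RR^k\to\C(S)$ that collapses no simplex. We then twist about the
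resulting curves, by amounts proportional to the barycentric
coordinates. This separates nearby points, except where the simplicial
map folds or overlaps itself. A $k$--simplex has $k+1$ curves, so one
parameter is left over, namely the total amount of twisting. We use it
at later levels to separate the remaining pairs. The way several scales
are stored in one function comes from Assouad \cite{As}, and postponing
information to later levels is an idea from \cite{BDS}. Gabai's theorem
on ending lamination space \cite{Ga} lets us move outwards in $\C(S)$
between twists. Finally, on spheres, a second kind of twisting adjusts
Teichm\"uller distances and removes the multiplicative error.

\section{Hyperbolic geometry}\label{S:hyp}

From now on $S=S_{g,p}$ has $\xi(S)=3g-3+p\ge2$, and $\Gamma$ is its
pure mapping class group, with a left-invariant word metric $d_\Gamma$.
Fix a point $X_0\in\T(S)$ and a curve $o$, and put
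\[
d_\T(\gamma,\gamma')=d_\T(\gamma X_0,\gamma'X_0),\qquad
d_\C(\gamma,\gamma')=d_\C(\gamma o,\gamma'o).
\]
The \emph{shadow} of $X\in\T(S)$ is a shortest curve on $X$. By Masur
and Minsky \cite{MM1}, the complex $\C(S)$ is hyperbolic, the shadow map
is coarsely Lipschitz, and shadows of Teichm\"uller geodesics are uniform
unparameterized quasi-geodesics. The next statement is Hamenst\"adt's
theorem \cite{Ham}, combined with Minsky's stability of thick geodesics
\cite{Mi}.

\begin{theorem}[Hamenst\"adt]\label{T:ham}
For every $\nu$ there is an $R$ with the following property. If a finite
sequence in $\T(S)$ and its shadow in $\C(S)$ are both
$\nu$--quasi-geodesics, then the sequence is at Hausdorff distance at
most $R$ from the Teichm\"uller geodesic joining its endpoints.
\end{theorem}

We use the sup norm $|\cdot|$ on $\RR^k$. Given $M\ge2$, write
$u_s=M^{-s}$.

\begin{lemma}\label{L:criteria}
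Let $F_s\colon\RR^k\to\Gamma$, $s=0,1,2,\dots$, be maps. Suppose there
are constants $C,P_0$ and $\lambda\ge1$ such that the following hold for
all $x,x'$ and all $s\le l$.
\begin{enumerate}
\item $d_\Gamma(F_s(x),F_{s+1}(x))\le C$, and
$d_\Gamma(F_s(x),F_s(x'))\le C$ if $|x-x'|\le u_s$.
\item $d_\C(F_s(x),F_l(x))\ge l-s-C$.
\item If $u_{s+1}<|x-x'|\le u_s$ and $l,l'>s+P_0$, then
\[
d_\C(F_l(x),F_{l'}(x'))\ge l+l'-2s-C.
\]
\item $\lambda^{-1}(l-s)\log M-C\le d_\T(F_s(x),F_l(x))\le
\lambda(l-s)\log M+C$.
\end{enumerate}
Then for every $n\le k+1$ there is a stable
$(\lambda,C')$--quasi-isometric embedding $\HH^n\to\T(S)$, for some $C'$.
\end{lemma}

\begin{proof}
Let $W$ be the set of points $(x,u_s)$, with $x\in[0,1]^k$, in the upper
half-space model of $\HH^{k+1}$. Send $(x,u_s)$ to $F_s(x)$. Given
$(x,u_l)$ and $(x',u_{l'})$ in $W$, let $s$ be the largest integer with
$s\le\min(l,l')$ and $|x-x'|\le u_s$. Then $|x-x'|+\max(u_l,u_{l'})$ is
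comparable to $u_s$, so the hyperbolic distance between the two points is
\begin{equation}\label{E:hyp}
(l+l'-2s)\log M+O(1).
\end{equation}
In particular the sequence
\[
(x,u_l),\dots,(x,u_s),\ (x',u_s),\dots,(x',u_{l'})
\]
is a uniform quasi-geodesic. By Property~1, our map is coarsely
Lipschitz. Moreover $d_\C(F_l(x),F_{l'}(x'))\ge l+l'-2s-O(1)$. This is
Property~3 if $l,l'>s+P_0$. If instead $l\le s+P_0$, say, then $F_l(x)$
is boundedly close to $F_s(x')$ and Property~2 applies.

Thus $W$ is quasi-isometrically embedded for each of $d_\Gamma$, $d_\T$
and $d_\C$. Theorem~\ref{T:ham}, applied to the sequence above, gives
\[
d_\T(F_l(x),F_{l'}(x'))=d_\T(F_l(x),F_s(x))+d_\T(F_s(x'),F_{l'}(x'))+O(1).
\]
By Property~4 and \eqref{E:hyp}, the multiplicative constant for $d_\T$
is $\lambda$.

The set $W$ is coarsely dense in a region containing arbitrarily large
balls. We pass to a limit, as in \cite{BK}. Move the centers of these
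balls to one point by isometries, and translate by $\Gamma$ so that this
point is sent to the identity. Since $\Gamma$ is locally finite, a
subsequence of the maps converges on a net. We obtain a map
$\HH^{k+1}\to\Gamma$ with the same estimates. Restrict it to $\HH^n$.
Its image in $\T(S)$ lies in the orbit of $X_0$, and is quasi-convex by
Theorem~\ref{T:ham}.
\end{proof}

\section{Twists and projections}

Two curves \emph{cross} if their intersection number is positive. For
curves $\alpha,\beta$ crossing $c$, let $\tw_c(\alpha,\beta)$ be their
relative twisting about $c$. This is the signed version of the annular
projection distance of \cite{MM2}. We use the following standard
properties, in which the constants depend only on $S$.
\begin{enumerate}
\item[(P1)] $\tw_c(\alpha,\delta)=\tw_c(\alpha,\beta)+\tw_c(\beta,\delta)+O(1)$,
and $|\tw_c(\alpha,\beta)|\le i(\alpha,\beta)+O(1)$.
\item[(P2)] Let $T=\prod T_b^{e(b)}$ be a product of Dehn twists about
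disjoint curves, none crossing $c$. Then
$\tw_c(\alpha,T\alpha)=e(c)+O(1)$, where $e(c)=0$ if $c$ is not among the
curves.
\item[(P3)] If $a,b,c$ pairwise cross, then one of $\tw_a(b,c)$ and
$\tw_b(a,c)$ is $O(1)$ \cite{Be}.
\item[(P4)] If $|\tw_c(\alpha,\beta)|$ is large enough, then every
geodesic from $\alpha$ to $\beta$ has a vertex not crossing $c$
\cite{MM2}. Hence
$d_\C(\alpha,\beta)\ge d_\C(\alpha,c)+d_\C(c,\beta)-2$.
\item[(P5)] $i(\alpha,\beta)\ge(|\tw_c(\alpha,\beta)|-O(1))\,i(\alpha,c)\,i(\beta,c)$.
\end{enumerate}
To see (P5), take geodesic representatives and lift to the annular cover
of $c$. Each essential lift of $\alpha$ meets each essential lift of
$\beta$ at least $|\tw_c(\alpha,\beta)|-O(1)$ times. Outside the standard
collar a lift makes at most half a turn on each side. So all but $O(1)$
of these intersections lie in the collar, which embeds in $S$.

Fix a finite filling set $\mu$ of curves containing $o$. When
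$\gamma\in\Gamma$ appears as an argument of $\tw_c$, it stands for any
curve of $\gamma\mu$ crossing $c$. The inequality in (P4) then holds for
$\gamma o$ and $\gamma'o$ whenever $|\tw_c(\gamma,\gamma')|$ is large
enough; it is trivial if one of these two curves does not cross $c$.

Let $B\supset\mu$ be a finite set of curves and let $D>0$. A
\emph{$(B,D)$--chain} is a sequence
$\gamma_0,\gamma_0',\gamma_1,\gamma_1',\dots$ in $\Gamma$, together with
multicurves $\tau_j\subset\gamma_jB$ and \emph{deep curves}
$a_j\in\tau_j$, such that
\begin{itemize}
\item $\gamma_j'=\prod_{c\in\tau_j}T_c^{e_j(c)}\gamma_j$ with
$e_j\ge0$, and $d_\Gamma(\gamma_j',\gamma_{j+1})\le D$;
\item $a_j$ crosses $a_{j+1}$, and at least one of any two consecutive
distances $d_\C(a_j,a_{j+1})$ is at least $3$.
\end{itemize}
Note that also $\tau_j\subset\gamma_j'B$. Put $n_j=e_j(a_j)$, and put
$e_j(c)=0$ for $c\notin\tau_j$. Arguments like the next one are familiar;
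compare \cite{CLM}.

\begin{lemma}\label{L:chain}
There is a $C_1=C_1(B,D)$ such that every $(B,D)$--chain with
$n_j\ge2C_1$ for all $j\ge1$ has the following properties.
\begin{enumerate}
\item For $i<j<l$, the curves $a_i,a_l$ cross $a_j$ and
\[
d_\C(a_i,a_l)\ge d_\C(a_i,a_j)+d_\C(a_j,a_l)-2 .
\]
\item For $i<l$ we have $i(a_i,a_l)\ge\prod_{i<j<l}(n_j/2)$.
\item Each curve $c$ lies in at most $C_1$ of the $\tau_j$, and for all
$l$,
\[
\Big|\tw_c(\gamma_0,\gamma_l)-\sum_{j<l}e_j(c)\Big|\le C_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Constants here depend only on $B$ and $D$. By (P1) and (P2),
$\tw_{a_j}(a_{j-1},a_{j+1})=n_j+O(1)$. We show by induction on $l-i$ that
$a_i,a_l$ cross $a_j$ and that $\tw_{a_j}(a_i,a_l)=n_j+O(1)$. If $i<j-1$
then $\tw_{a_{j-1}}(a_i,a_j)$ is large by induction. So $a_i$ crosses
$a_j$ by (P1), and $\tw_{a_j}(a_i,a_{j-1})$ is bounded by (P3). The same
holds for $\tw_{a_j}(a_{j+1},a_l)$. These bounds come from (P3) alone, so
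the error does not grow in the induction. Now (P4) gives the first
property. By (P5), $i(a_i,a_l)\ge(n_{i+1}/2)\,i(a_{i+1},a_l)$ when
$l>i+1$, which gives the second.

By the first property, $(a_j)$ is a uniform quasi-geodesic. Fix a large
radius. The indices $j$ for which $a_j$ lies within this radius of $c$
are contained in an interval $I$ of bounded length, and $c\notin\tau_j$
for $j\notin I$. A geodesic joining two deep curves on the same side of
$I$ stays far from $c$. By (P4), the parts of the chain before and after
$I$ therefore contribute $O(1)$ to $\tw_c$. For $j\in I$ we have
$\tw_c(\gamma_j',\gamma_{j+1})=O(1)$ and
$\tw_c(\gamma_j,\gamma_j')=e_j(c)+O(1)$. The latter is (P2) if $c$
crosses no curve of $\tau_j$. Otherwise it follows from (P1), by
comparing with a curve of $\tau_j\subset\gamma_jB\cap\gamma_j'B$ that
crosses $c$. Summing gives the third property.
\end{proof}

\section{Teichm\"uller spaces}

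\subsection{Distances}

\begin{lemma}\label{L:dist}
For each finite set $B$ of curves there is a $C$ as follows.
\begin{enumerate}
\item If $T$ is a multitwist about disjoint curves of $\gamma B$, with
exponents in $[0,e]$ and $e\geq1$, then $d_\T(\gamma,T\gamma)\le\log e+C$.
\item If $\alpha\in\gamma B$ and $\beta\in\gamma'B$ cross, then
$d_\T(\gamma,\gamma')\ge\log i(\alpha,\beta)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The twisting curves have disjoint annular neighborhoods of definite
modulus on $\gamma X_0$. Shearing these annuli realizes $T$ with
dilatation $O(e^2)$. For the second part put $X=\gamma X_0$ and
$Y=\gamma'X_0$. The length-area inequality and the quasi-invariance of
extremal length give
\[
i(\alpha,\beta)^2\le\mathrm{Ext}_Y(\alpha)\,\mathrm{Ext}_Y(\beta)
\le \exp(2d_\T(X,Y))\,\mathrm{Ext}_X(\alpha)\,\mathrm{Ext}_Y(\beta),
\]
and the last two factors are bounded.
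\end{proof}

\subsection{Returning to the thick part}

We recall a construction of Ji and Wolpert \cite{JW}.

\begin{lemma}\label{L:retract}
For small $\epsilon$ there is a continuous equivariant map
$\rho\colon\T(S)\to\T_\epsilon(S)$ such that a shortest curve of $X$ is a
shortest curve of $\rho(X)$.
\end{lemma}

\begin{proof}
Curves of length at most $2\epsilon$ are disjoint. Fenchel--Nielsen
coordinates and a partition of unity therefore give an invariant vector
field along which all such curves lengthen at unit speed. Forward orbits
stay in a thick part, so they are complete. If $X$ has systole
$\ell<\epsilon$, flow for time $\epsilon-\ell$. Otherwise leave $X$
fixed.
\end{proof}

\subsection{Branched covers}

\begin{proof}[Proof that part 1 of Theorem~\ref{T:main} implies part 2]
Put $q=2g+2+\lfloor p/2\rfloor$. Take the double cover of the sphere
branched over $2g+2$ of the $q$ marked points. Mark both preimages of each
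remaining point, and also one ramification point if $p$ is odd. The cover
is $S_{g,p}$. A quadratic differential with simple poles at marked points
pulls back to one of the same kind, so Teichm\"uller maps lift to
Teichm\"uller maps. This gives an isometric embedding
$\T(S_{0,q})\to\T(S_{g,p})$. It takes thick parts into thick parts, by
Mumford's criterion, because a finite index subgroup of the mapping class
group lifts; see \cite[Section 4.4]{LS}. It takes geodesics to geodesics,
so it preserves quasi-convexity. Finally $q-3=2g-1+\lfloor p/2\rfloor$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{P:upper}]
Let $\Lambda$ be a torsion-free cocompact lattice in
$\mathrm{Isom}(\HH^n)$, and let $\Gamma_0$ be a torsion-free subgroup of
finite index in $\Gamma$. Since $\Gamma_0$ acts properly and cocompactly
on each thick part, we obtain a coarse embedding $\Lambda\to\Gamma_0$.
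Sauer \cite{Sa} proved that a coarse embedding of a group of finite
cohomological dimension cannot decrease that dimension. Hence
$n=\mathrm{cd}\,\Lambda\le\mathrm{cd}\,\Gamma_0$. By Harer \cite{Ha}, the
right-hand side is the number in the statement.
\end{proof}

\section{Families and moves}

We treat two cases together.
\begin{itemize}
\item The \emph{planar case}: $S=S_{0,p}$ with $p\ge5$, and $k=p-4$. Call
two of the punctures $0$ and $\infty$. Let $\X\subset\C(S)$ be the full
subcomplex spanned by the curves separating them.
\item The \emph{non-planar case}: $g,p\ge1$, $k=2g+p-3\ge1$ and
$\X=\C(S)$.
\end{itemize}
In both cases $\X$ is $\Gamma$--invariant and $k\le\xi(S)-1$.

\subsection{Connectivity}

In the planar case, number the other punctures $1,\dots,m$, where
$m=p-2$. The \emph{lower set} of a curve of $\X$ consists of those on the
same side as $0$. Disjoint curves have nested lower sets. For a directed
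graph $G$ on $\{1,\dots,m\}$, let $\X(G)$ be the full subcomplex spanned
by the curves whose lower set contains $j$ but not $i$, for some edge
$i\to j$.

The next lemma is a statement of Lefschetz type, and its proof is in the
spirit of \cite{AF}. In it we allow any $m\ge2$, with simplices always
consisting of disjoint curves.

\begin{lemma}\label{L:shear}
If $G$ is connected as an undirected graph, then $\X(G)$ is
$(m-3)$--connected.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the space of $m$ distinct labeled points
$(\eta_i,\theta_i)$ in the cylinder $\RR\times\RR/\ZZ$, modulo
translations. This is the moduli space of $S_{0,m+2}$. It has dimension
$2m-2$ and its universal cover is the contractible space $\T$.

For a curve $c\in\X$, let $O_c\subset\T$ be the open set where $c$ is
represented by a horizontal circle missing the points. An intersection
$O_{c_1}\cap\dots\cap O_{c_r}$ is nonempty exactly when the curves are
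disjoint, and then it is contractible. Indeed, cutting along the circles
identifies it with the product of the Teichm\"uller spaces of the pieces
and $r$ copies of $\RR_{>0}\times\RR$, which record the gaps in height and
the twists. By the nerve theorem, $\X(G)$ is homotopy equivalent to
\[
\Omega=\bigcup_{c\in\X(G)}O_c=\{\eta_i>\eta_j\text{ for some edge }i\to j\}
\subset\T .
\]
Put $\phi=\log\sum_{i\to j}e^{\eta_i-\eta_j}$. This is a convex function
of $\eta$. If $G$ has $|G|$ edges, then $\Omega$ contains
$\Omega_0=\{\phi>\log|G|\}$.

Consider a sphere of dimension at most $m-3$ in $\Omega$. Stretching the
heights $\eta_i$ by a large factor homotopes it, inside $\Omega$, into
$\Omega_0$. Fill it with a disk in $\T$. We will flow the disk into
$\Omega_0$ without decreasing $\phi$, which proves the lemma.

Let $w_i=\partial\phi/\partial\eta_i$. Choose a smooth even function
$\kappa$ on $\RR/\ZZ$ with all Fourier coefficients positive. Consider the
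bounded vector field
\[
\dot\theta_i=0,\qquad \dot\eta_i=\sum_j\kappa(\theta_i-\theta_j)\,w_j .
\]
Points with the same angle move at the same speed, so they never collide.
Thus we get a complete flow on $\mathcal M$, and on $\T$. Along it,
\[
\dot\phi=\sum_{i,j}\kappa(\theta_i-\theta_j)w_iw_j\ge0,\qquad
\ddot\phi=2\,\mathrm{Hess}\,\phi(\dot\eta,\dot\eta)\ge0 .
\]
Call a maximal set of points with the same angle a \emph{column}. Then
$\dot\phi=0$ exactly when $\sum w_i\delta_{\theta_i}=0$, that is, when the
$w_i$ sum to zero on each column.

Fix a partition into $r$ columns. The angles then have $r-1$ degrees of
freedom. Since $G$ is connected, $e^\phi$ has positive definite Hessian in
$\eta$ modulo translations. So the column sums impose $r-1$ independent
conditions on the $m-1$ height parameters. Hence $\{\dot\phi=0\}$ is a
finite union of submanifolds of dimension $m-1$, and of codimension $m-1$.
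Our disk has dimension at most $m-2$, so after a perturbation it misses
this set. Then $\dot\phi$ has a positive lower bound on the disk. As
$\ddot\phi\ge0$, the flow carries the disk into $\Omega_0$.
\end{proof}

Recall that a join of $(d_i-2)$--connected complexes is
$(\sum d_i-2)$--connected, the empty complex being $(-2)$--connected.

\begin{lemma}\label{L:CM}
In both cases $\X$ is $(k-1)$--connected, and the link of a simplex with
$r$ vertices is $(k-r-1)$--connected.
\end{lemma}

\begin{proof}
In the planar case apply Lemma~\ref{L:shear} to the complete directed
graph. A link is a join of $r+1$ complexes of the same kind, with
$m_0+\dots+m_r=m$ punctures. So it is $(m-r-3)$--connected, and $k=m-2$.

For the non-planar case we use Harer's theorem \cite{Ha}. The curve
complex of a punctured surface with Euler characteristic $\chi$ is
$(|\chi|-2)$--connected in positive genus, and $(|\chi|-3)$--connected in
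genus zero. Here $k=|\chi(S)|-1$. Cutting $S$ along $r$ curves leaves at
most $r$ planar pieces. So the link is $(|\chi(S)|-r-2)$--connected.
\end{proof}

\subsection{Families}

A \emph{$(u,L)$--family} is a map $F\colon\RR^k\to\Gamma$ such that
$d_\Gamma(F(x),F(x'))\le L$ whenever $|x-x'|\le u$.

Let $U_L$ be the simplicial complex with vertex set
$\Gamma\times\{0,\dots,k\}$, in which vertices span a simplex if their
second coordinates are distinct and their first coordinates are pairwise
within distance $L$. It is locally finite and has dimension at most $k$.
The group $\Gamma$ acts on it freely, with compact quotient.

Triangulate $\RR^k$ by barycentrically subdividing the cubical grid of
side $u$. Color each vertex by the dimension of its cube. A
$(u,L)$--family $F$ then defines a simplicial map
\[
\hat F\colon\RR^k\to U_L,\qquad v\mapsto(F(v),\mathrm{color}(v)),
\]
which is injective on each simplex. We make all our choices equivariantly
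on $U_L$ and pull them back by $\hat F$. This is why the constants below
do not depend on $F$ or $u$. The \emph{carrier} of a point is the smallest
simplex containing it.

\subsection{The outward move}

\begin{lemma}\label{L:far}
There is an $L_0=L_0(S)$ such that for all $L$ and $R$ there is a $D\ge1$
with the following property. For every $(u,L)$--family $F$ there is a
$(u/D,L_0)$--family $F'$ such that, for all $x$,
\[
d_\Gamma(F(x),F'(x))\le D\quad\text{and}\quad d_\C(F(x),F'(x))\ge R .
\]
\end{lemma}

\begin{proof}
The boundary $\partial\C(S)$ is the space of ending laminations
\cite{Kl}, which Gabai \cite{Ga} proved to be $(\xi(S)-2)$--connected. As
$k\le\xi(S)-1$, there is a continuous equivariant map
$\omega\colon U_L\to\partial\C(S)$.

At $y\in U_L$ we measure Gromov products from $\gamma o$, where
$(\gamma,i)$ is a vertex of the carrier of $y$. The choice of vertex
changes them by an amount bounded in terms of $L$. Fix a large $R'$.
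Subdivide $U_L$ barycentrically until the images under $\omega$ of any two
points of a simplex have product at least $R'$. Send each vertex $w$ of
the subdivision, equivariantly, to a point of $\T(S)$ whose shadow has
product at least $R'$ with $\omega(w)$. Extend over the simplices by
repeated coning along Teichm\"uller geodesics, using the invariant
ordering of their vertices. This gives a continuous equivariant map
$\Phi\colon U_L\to\T(S)$.

Shadows of Teichm\"uller geodesics are uniform quasi-geodesics, so each
coning lowers the products by a bounded amount. Hence the shadow of
$\Phi(y)$ is at distance at least $R'-C(S,L)$ from $\gamma o$. By
Lemma~\ref{L:retract}, the same holds for $\rho\Phi(y)\in\T_\epsilon(S)$.

Choose $r$ so that $\T_\epsilon(S)$ lies within distance $r$ of
$\Gamma X_0$. Choose $L_0$ so that $d_\T(\gamma,\gamma')\le2r+1$ implies
$d_\Gamma(\gamma,\gamma')\le L_0$. These depend only on $S$. Let $F'(x)$
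be an element with $F'(x)X_0$ within distance $r$ of $\rho\Phi\hat F(x)$.
For $R'$ large we have $d_\C(F(x),F'(x))\ge R$. The remaining claims hold
for large $D$, because $\rho\Phi$ is continuous and equivariant and
$U_L/\Gamma$ is compact.
\end{proof}

\subsection{The twisting move}\label{S:twist}

Put $U=U_{L_0}$. Galatius and Randal-Williams \cite[Theorem 2.4]{GRW},
extending a lemma of Hatcher and Wahl, proved the following for any
complex $\X$ satisfying the conclusion of Lemma~\ref{L:CM}. If $j\le k$,
then a simplicial map from a PL triangulation of $\partial I^j$ to $\X$
that is injective on each simplex extends to such a map on a PL
triangulation of $I^j$. Apply this to one simplex of $U$ in each orbit,
skeleton by skeleton. We obtain an invariant PL triangulation $U'$ of $U$,
refining the original one, and an equivariant simplicial map
\[
f\colon U'\to\X
\]
that is injective on each simplex.

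Let $F$ be a $(u,L_0)$--family. Pull $U'$ back by $\hat F$ to a
triangulation of $\RR^k$. Write $b_v$ for its barycentric coordinates and
$c_v=f(\hat F(v))$ for the curve at a vertex $v$. Up to translation and
scaling by $u$, only finitely many patterns occur in balls of radius $4u$.
So there is a constant $A=A(S)\geq1$ with
\begin{equation}\label{E:bilip}
A^{-1}|x-x'|/u\le\max_v|b_v(x)-b_v(x')|\le A|x-x'|/u
\qquad\text{if }|x-x'|\le u .
\end{equation}
There is also a finite set $B$ such that $c_v\in F(x)B$ whenever $v$ and
$x$ lie in a common closed simplex.

Given $Q\ge1$ and a $(1/u)$--Lipschitz function $h\colon\RR^k\to[1,2]$,
define
\begin{equation}\label{E:twist}
F'(x)=\prod_vT_{c_v}^{\lfloor Qh(x)b_v(x)\rfloor}\,F(x).
\end{equation}

\begin{lemma}\label{L:twist}
The map $F'$ is a $(u/Q,L_1)$--family, where $L_1$ depends only on $S$.
\end{lemma}

\begin{proof}
A segment of length at most $u$ is cut into boundedly many pieces, each in
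one closed simplex. So we may assume that $x$ and $x'$ lie in one simplex,
with $|x-x'|\le u/Q$. The twists involved commute, and their exponents at
$x$ and $x'$ differ by a bounded amount. Thus if $F'(x)=TF(x)$, then
$F'(x')=T\delta F(x')$, where $\delta$ is a bounded product of twists
about curves of $F(x)B$. Therefore
$d_\Gamma(F'(x),F'(x'))=d_\Gamma(F(x),\delta F(x'))$ is bounded.
\end{proof}

\subsection{The clock move}

The twisting move shrinks the scale by a factor $Q$ and travels a
Teichm\"uller distance of about $\log Q$. The next move shrinks the scale
by a factor $N$, but can travel about $2\log N$.

\begin{lemma}\label{L:clock}
In the planar case, after enlarging $B$ and $L_1$, the following holds.
Let $F$ be a $(u,L_0)$--family, let $N$ be a positive integer, and let
$\nu\colon\RR^k\to[1,N]$ be $(N/u)$--Lipschitz. Then there are maps
$F',F''\colon\RR^k\to\Gamma$ with these properties.
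\begin{enumerate}
\item $F'(x)$ is obtained from $F(x)$ by a multitwist about curves of
$F(x)B$, with exponents in $[0,N]$.
\item $F''(x)$ is obtained from $F'(x)$ by a multitwist about curves of
$F'(x)B$, with exponents in $[0,\nu(x)]$.
\item Some curve with exponent $N$ in the first multitwist crosses some
curve with exponent at least $\nu(x)/(k+1)-1$ in the second.
\item $F''$ is a $(u/N,L_1)$--family.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_v$ denote the barycentric coordinates on $U'$, and put
$\zeta=1/(4k+4)$. For $y\in U$ define sets of vertices
\[
V(y)=\{v: b_v(y)>2\zeta\}\ne\emptyset,\qquad
J(y)=\{v:\zeta\le b_v(y)\le2\zeta\}.
\]
The first multitwist will be at full strength on $V(y)$, and will vary
only on $J(y)$. So the second must use curves that miss $f(J(y))$ and
cross $f(V(y))$. We construct these curves first.

Cut $S$ along $f(J(y))$, and let $Y(y)$ be the union of the pieces that
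contain a curve of $f(V(y))$. For a pair $(V,Y)$ arising in this way, let
$Z(V,Y)\subset\X$ be the full subcomplex spanned by the non-peripheral
curves in $Y$ whose lower set is not nested with that of some curve of
$f(V)$. Every such curve crosses a curve of $f(V)$.

Each component $Y_r$ of $Y$ is an annulus with $m_r\ge2$ punctures. Put
$\xi(Y)=\sum(m_r-1)$. Let $G_r$ be the directed graph on the punctures of
$Y_r$ having an edge $i\to j$ when the lower set of some curve of $f(V)$
contains $i$ but not $j$. It contains a spanning complete bipartite graph,
so it is connected. The complex $Z(V,Y)$ is the join of the complexes
$\X(G_r)$. By Lemma~\ref{L:shear} it is $(\xi(Y)-2)$--connected.

Order the pairs by declaring $(V,Y)<(V',Y')$ if $V\subset V'$,
$Y\subset Y'$ and $\xi(Y)<\xi(Y')$. Then $Z(V,Y)\subset Z(V',Y')$. Let
$\mathcal P$ be the order complex of this poset. The group $\Gamma$ acts
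on it freely, since it acts freely on the simplices $V$. A simplex of
$\mathcal P$ with top element $(V,Y)$ has dimension at most $\xi(Y)-1$.
So, working skeleton by skeleton, we find an equivariant map
$\mathcal P\to\X$ taking every such simplex into $Z(V,Y)$.

Cut the simplices of $U'$ into cells along the level sets $b_v=\zeta$ and
$b_v=2\zeta$. The sets $V$ and $J$ are constant on open cells. Suppose $y$
lies in the closure of the cell of $y'$. Then
\[
J(y')\subset J(y),\qquad V(y)\subset V(y')\subset V(y)\cup J(y),
\]
and so $Y(y)\subset Y(y')$. If the pairs at $y$ and $y'$ differ, then some
curve of $f(J(y))$ is non-peripheral in $Y(y')$; here we use that $f$ is
injective on simplices. Hence $\xi(Y(y))<\xi(Y(y'))$. The map from cells
to pairs thus preserves order. It induces a simplicial map from the
barycentric subdivision of the cell structure to $\mathcal P$. Compose
this with $\mathcal P\to\X$ and take an equivariant simplicial
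approximation. We obtain a further invariant subdivision $U''$ and an
equivariant simplicial map $f'\colon U''\to\X$ with
\begin{equation}\label{E:carried}
f'(y)\in Z(V(y),Y(y))\quad\text{for all }y\in U .
\end{equation}

Write $b'_w$ for the barycentric coordinates on $U''$. Let $\chi$ be the
continuous function that is $0$ on $[0,\zeta]$, is $1$ on $[2\zeta,1]$,
and is linear in between. With $y=\hat F(x)$, set
\[
T_1(x)=\prod_vT_{f(v)}^{\lfloor N\chi(b_v(y))\rfloor},\qquad
T_2(x)=\prod_wT_{f'(w)}^{\lfloor\nu(x)b'_w(y)\rfloor},
\]
and put $F'=T_1F$ and $F''=T_1T_2F$. Then $F''$ is obtained from $F'$ by
twisting about the curves $T_1f'(w)$. The first two properties follow by
cocompactness. For the third, take $w$ with $b'_w(y)\ge1/(k+1)$. By
\eqref{E:carried}, $f'(w)$ crosses $f(v)$ for some $v\in V(y)$, and hence
so does $T_1f'(w)$.

For the fourth property we may assume that $|x-x'|\le u/N$ and that $x,x'$
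lie in one closed simplex $\Delta$ of the pullback of $U''$. Let $y_0$ be
the image of an interior point of $\Delta$. If $v\notin J(y_0)$ then
$\chi(b_v)$ is constant on $\Delta$. So $T_1(x)^{-1}T_1(x')$ is a bounded
product of twists about $f(J(y_0))$. By \eqref{E:carried}, these commute
with all the twists that occur in $T_2$ on $\Delta$. Hence
$F''(x')=T_1(x)T_2(x)\,\delta F(x')$, where $\delta$ is a bounded product
of twists about curves of $F(x)B$. We conclude as in Lemma~\ref{L:twist}.
\end{proof}

\section{A recursive construction}

We now build maps $F_s$ satisfying Lemma~\ref{L:criteria}, with
$\lambda=1$ in the planar case and with $\lambda$ as close to $1$ as we
like in the non-planar case. Together with Proposition~\ref{P:upper}, this
proves Theorems~\ref{T:main} and~\ref{T:punctured}.

\subsection{The levels}

The order in which the constants are chosen matters. We have $L_0$, $L_1$
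and $B$ from the last section, and we may assume $\mu\subset B$. Put
$R=12+2\max_{b\in B}d_\C(o,b)$. Take $D$ from Lemma~\ref{L:far}, applied
to $L_1$ and $R$, and take $C_1=C_1(B,D)$ from Lemma~\ref{L:chain}. Call a
constant \emph{fixed} if it depends only on these data. Next we choose an
integer $N$, large compared with the fixed constants. Last we choose $Q$,
large compared with $N$. Put
\[
M=N^{3/2}Q,\qquad u_s=M^{-s}.
\]
The notation $O(1)$ now allows dependence on $N$ and $Q$, but not on
points or levels.

Apply the outward move to the constant family $1\in\Gamma$ to get a
$(1,L_0)$--family $F_0$. Given a $(u_s,L_0)$--family $F_s$, we obtain
$F_{s+1}$ by performing the following moves in turn.
\begin{enumerate}
\item The twisting move, with a $(1/u_s)$--Lipschitz function
$h_s\colon\RR^k\to[1,2]$.
\item The outward move.
\item In the planar case only: the clock move, with an
$(N/u_s)$--Lipschitz function $\nu_s\colon\RR^k\to[N^{1/4},N]$, and then
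the outward move again.
\end{enumerate}
These moves divide the scale by at most $QD^2N\le M$. So $F_{s+1}$ is a
$(u_{s+1},L_0)$--family, and Property~1 of Lemma~\ref{L:criteria} holds.
We choose $h_s$ and $\nu_s$ below, using only $F_0,\dots,F_s$. The
estimates in this subsection are uniform over all choices.

Let $t_s(x)$ be the vector, indexed by curves, of exponents in
\eqref{E:twist} at level $s$ before rounding. Its $c_v$--entry is
$Qh_s(x)b_v(x)$ for $v$ in the carrier of $x$, and its other entries are
zero. Let $\sigma_s(x)$ be its support. Let $c_s(x)$ be a curve with
largest entry; this entry is at least $Q/(k+1)$.

For each $x$, the successive moves form a $(B,D)$--chain. It starts with
$\gamma_0=\gamma_0'=1$ and $\tau_0=\{o\}$. Its other deep curves are the
$c_s(x)$ and, in the planar case, the two curves in part~3 of
Lemma~\ref{L:clock} at each level. Two deep curves separated by an outward
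move are at distance at least $12$, by the choice of $R$. For $N$ large,
Lemma~\ref{L:chain} applies. Writing $r_s(x)=d_\C(o,c_s(x))$, its first
part gives
\begin{equation}\label{E:progress}
d_\C(c_s(x),c_l(x))\ge12\quad\text{and}\quad r_l(x)\ge r_s(x)+10(l-s)
\qquad\text{for }s<l.
\end{equation}
Since $c_s(x)\in F_s(x)B$, Property~2 follows.

The clock exponents are at most $N$. So the third part of
Lemma~\ref{L:chain} gives an $E_0$, \emph{depending on $N$ but not on
$Q$}, such that for every curve $c$
\begin{equation}\label{E:record}
\Big|\tw_c(1,F_l(x))-\sum_{s<l}t_s(x)(c)\Big|\le E_0 .
\end{equation}
Let $E$ be $2E_0$ plus a fixed constant, large enough to absorb the errors
in (P1) and the threshold in (P4). We require $Q/(k+1)>E$.

\subsection{Separating points}

Write $\|\cdot\|$ for the sup norm on vectors. The entries of $t_s(x)$ sum
to $Qh_s(x)$, and at most $k+1$ are nonzero. Therefore
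\begin{equation}\label{E:sum}
Q\,|h_s(x)-h_s(x')|\le(2k+2)\,\|t_s(x)-t_s(x')\| .
\end{equation}
We first show that a fixed number of functions detect the pairs that $t_s$
fails to separate.

\begin{lemma}\label{L:debt}
There are a fixed integer $q$, and a $\delta\in(0,\frac12]$ independent of
$Q$, with the following property. For each $s$ there are
$(1/u_{s+1})$--Lipschitz functions
$\Psi_{s,1},\dots,\Psi_{s,q}\colon\RR^k\to[-1,1]$, determined by $F_s$,
such that if
\[
u_{s+1}<|x-x'|\le u_s\quad\text{and}\quad\|t_s(x)-t_s(x')\|\le E,
\]
then $|\Psi_{s,i}(x)-\Psi_{s,i}(x')|\ge\delta$ for some $i$.
\end{lemma}

\begin{proof}
Consider the triangulation of $\RR^k$ used in the twisting move at level
$s$. Label its vertices with a fixed number of labels, so that distinct
vertices within distance $3u_s$ have different labels. For each label $i$
put
\[
\psi_i(x)=\min\Big\{1,\ Q\sum_{v\text{ labeled }i}b_v(x)\Big\}.
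\]
Put $\Lambda=(2k+3)AEN^{3/2}$ and $\delta=1/(4\Lambda)$. Our functions are
the $\psi_i$, together with the sine and the cosine of
$x_j/(\Lambda u_{s+1})$ for each coordinate $x_j$. Since
$Q/u_s=N^{-3/2}/u_{s+1}$, they are all $(1/u_{s+1})$--Lipschitz when $N$
is large.

Let $x,x'$ be as in the statement. We may assume that
$|\psi_i(x)-\psi_i(x')|<\frac12$ for all $i$. By \eqref{E:sum} and
$h_s\geq1$, the vectors $t_s/(Qh_s)$ at $x$ and at $x'$ differ by at most
$(2k+3)E/Q$.

Suppose that $b_v(x)\ge1/Q$. Then the carrier of $x'$ has a vertex with
the same label as $v$, and this vertex must be $v$ itself. The curves at
the vertices of a simplex are distinct. So the $c_v$--entries of our two
vectors are $b_v(x)$ and $b_v(x')$, and
\[
|b_v(x)-b_v(x')|\le(2k+3)E/Q .
\]
The same holds if $b_v(x')\ge1/Q$, and it is trivial if both coordinates
are less than $1/Q$. Now \eqref{E:bilip} gives
$|x-x'|\le\Lambda u_{s+1}$. Thus one of the angles
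$x_j/(\Lambda u_{s+1})$ changes by an amount between $1/\Lambda$ and $1$.
Its sine or its cosine then changes by at least $\delta$.
\end{proof}

We can now define the functions $h_m$. Put $P=2q$ and
$\varepsilon=\delta/8$. Group the levels into blocks of length $P$. Each
block will record the functions $\Psi$ of the block before it. For $m<P$
put $h_m=3/2$. Otherwise write
\[
m=(\ell+1)P+2(i-1)+e,\qquad \ell\ge0,\quad 1\le i\le q,\quad e\in\{0,1\},
\]
and put
\[
h_m=\frac32+\sum_{\substack{0\le j<P\\ j\equiv e\bmod2}}
\varepsilon^{j+1}\,\Psi_{\ell P+j,\,i}.
\]
This function takes values in $[1,2]$ and is $(1/u_m)$--Lipschitz.

\begin{lemma}\label{L:code}
If $Q$ is large and $u_{s+1}<|x-x'|\le u_s$, then
$\|t_m(x)-t_m(x')\|>E$ for some $m\le s+2P$.
\end{lemma}

\begin{proof}
If $m=s$ does not work, take $i$ from Lemma~\ref{L:debt}. Write
$s=\ell P+j$ with $0\le j<P$, and let $m$ be the level given by $\ell$,
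$i$ and the parity of $j$. Consider the terms of $h_m(x)-h_m(x')$. The
$j$th has size at least $\varepsilon^{j+1}\delta$. The later ones total at
most $\varepsilon^{j+1}\delta/2$. The earlier ones come from levels at
most $s-2$, so those functions are $(1/u_{s-1})$--Lipschitz, and these
terms total at most $u_s/u_{s-1}\le1/Q$. Hence
\[
Q\,|h_m(x)-h_m(x')|\ge Q\varepsilon^P\delta/2-1 .
\]
None of $\varepsilon,\delta,P,E$ depends on $Q$. So for large $Q$ the
right-hand side exceeds $(2k+2)E$, and \eqref{E:sum} finishes the proof.
\end{proof}

We now verify Property~3, with $P_0=2P$. Let $u_{s+1}<|x-x'|\le u_s$, and
let $m\le s+2P$ be the \emph{least} level with $\|t_m(x)-t_m(x')\|>E$. We
claim that there is a curve $c$ such that
\begin{itemize}
\item $|t_m(x)(c)-t_m(x')(c)|>E$;
\item $c$ lies in neither $\sigma_j(x)$ nor $\sigma_j(x')$ for any
$j\ne m$;
\item $d_\C(o,c)\le\min\{r_m(x),r_m(x')\}+2$.
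\end{itemize}

Suppose first that $\sigma_m(x)$ and $\sigma_m(x')$ share a curve. Take
any $c$ with the first property. It is within distance $2$ of both
$c_m(x)$ and $c_m(x')$, so the other two properties follow from
\eqref{E:progress}.

Suppose instead that they share no curve, and that $r_m(x)\le r_m(x')$,
say. Take $c=c_m(x)$. The first and third properties are clear, and
$c\notin\sigma_j(x)$ for $j\neq m$ by \eqref{E:progress}. For $j<m$, the
minimality of $m$ and $Q/(k+1)>E$ give $c_j(x)\in\sigma_j(x')$. As $c$ is
far from $c_j(x)$, it is not in $\sigma_j(x')$. For $j>m$, the curves of
$\sigma_j(x')$ are at distance at least $r_m(x')+9$ from $o$, so again
$c\notin\sigma_j(x')$. This proves the claim.

Now let $l,l'>s+2P$. By the claim, \eqref{E:record} and the choice of $E$,
the twisting $\tw_c(F_l(x),F_{l'}(x'))$ is large enough for (P4). Using
\eqref{E:progress} once more,
\begin{align*}
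d_\C(F_l(x),F_{l'}(x'))
&\ge d_\C(F_l(x)o,c)+d_\C(c,F_{l'}(x')o)-2\\
&\ge \big(r_l(x)-r_m(x)\big)+\big(r_{l'}(x')-r_m(x')\big)-O(1)\\
&\ge l+l'-2s-O(1).
\end{align*}
This is Property~3.

\subsection{Keeping time}

It remains to prove Property~4. Upper bounds come from the first part of
Lemma~\ref{L:dist}. Lower bounds come from its second part, applied to
$c_s(x)$ and $c_l(x)$, together with the second part of
Lemma~\ref{L:chain}.

In the non-planar case these give a fixed constant $C_2$ with
\[
(l-s)(\log Q-C_2)-O(1)\le d_\T(F_s(x),F_l(x))\le(l-s)(\log Q+C_2).
\]
Since $\log M=\log Q+\frac32\log N$, Property~4 holds for any given
$\lambda>1$ once $Q$ is large. As $k+1=2g+p-2$, this proves
Theorem~\ref{T:punctured}. \qed

\medskip
In the planar case they give a fixed constant $C_2$ with
\[
d_\T(F_s(x),F_{s+1}(x))\le\log Q+\log N+\log\nu_s(x)+C_2 ,
\]
and such that, if $\nu_j(x)=N$ for $s\le j<l$, then
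\[
d_\T(F_s(x),F_l(x))\ge(l-s)(\log Q+2\log N-C_2)-O(1).
\]
We require $\frac14\log N\ge C_2+1$. The clock then has a slow setting and
a fast setting:
\begin{align}
d_\T(F_s(x),F_{s+1}(x))&\le\log M
&&\text{if }\nu_s(x)=N^{1/4},\label{E:slow}\\
d_\T(F_s(x),F_l(x))&\ge(l-s)\log M-O(1)
&&\text{if }\nu_j(x)=N\text{ for }s\le j<l.\label{E:fast}
\end{align}

We choose between them according to the accumulated error
\[
\Delta_s(x)=d_\T(1,F_s(x))-s\log M .
\]
Since $F_s$ is a $(u_s,L_0)$--family, there is a fixed $C_3>0$ such that
$\Delta_s$ varies by at most $C_3$ on sets of diameter at most $u_s$. The
sets $\{\Delta_s\le-C_3\}$ and $\{\Delta_s\ge C_3\}$ are therefore at
distance at least $u_s$. Let $\nu_s\colon\RR^k\to[N^{1/4},N]$ be an
$(N/u_s)$--Lipschitz function equal to $N$ on the first set and to
$N^{1/4}$ on the second.

Fix $x$. By Properties~1 and~2, Theorem~\ref{T:ham} applies to the
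sequence $1,F_0(x),F_1(x),\dots$. So for $s\le l$,
\begin{equation}\label{E:additive}
d_\T(F_s(x),F_l(x))=(l-s)\log M+\Delta_l(x)-\Delta_s(x)+O(1).
\end{equation}
It remains to show that $\Delta_s(x)$ is bounded. Both $\Delta_0(x)\geq0$
and the increments $\Delta_{s+1}(x)-\Delta_s(x)$ are $O(1)$. If
$\Delta_s(x)\ge C_3$, then $\Delta_{s+1}(x)\le\Delta_s(x)$ by
\eqref{E:slow} and the triangle inequality. This bounds $\Delta_s(x)$ from
above.

Now suppose $\Delta_l(x)\le-C_3$. Let $s$ be least such that
$\Delta_j(x)\le-C_3$ for $s\le j\le l$. Then $s\geq1$ and
$\Delta_{s-1}(x)>-C_3$, so $\Delta_s(x)\ge-O(1)$. By \eqref{E:fast} and
\eqref{E:additive}, $\Delta_l(x)\ge\Delta_s(x)-O(1)$. This bounds
$\Delta_l(x)$ from below.

Hence \eqref{E:additive} is Property~4 with $\lambda=1$. Since $k+1=p-3$,
Lemma~\ref{L:criteria} completes the proof of Theorem~\ref{T:main}. \qed

\end{document}
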